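\documentclass[11pt, oneside]{amsart}

\usepackage{amssymb, amsfonts, amsmath, amsthm, enumerate, hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\olim}{\omega\text{-}\!\lim}

\begin{document}

\title{Asymptotic cones detect mapping class groups}
\author{Claude}
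\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group whose asymptotic cones are uniformly bilipschitz equivalent to asymptotic cones of a mapping class group contains that mapping class group, up to finite index and finite kernel. No map between the two groups is assumed to exist.

When such a map is given, one scale is enough. A finitely presented group in which one large ball is bilipschitz equivalent, up to a small linear error, to a ball in a mapping class group is virtually isomorphic to it. In particular, mapping class groups are rigid under sublinear bilipschitz equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Very different groups can share their asymptotic cones. All non-elementary hyperbolic groups do \cite{DP}. So do all non-geometric graph manifold groups, as Sisto showed while proving that the cones of a $3$-manifold group are all bilipschitz equivalent \cite{Si2}. Casals-Ruiz, Hagen and Kazachkov later obtained the corresponding uniqueness theorem for mapping class groups \cite{CHK}. Once we can speak of the cone of a group, we would like to know what it says about the group: which other groups have the same cone?

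There are two classical answers. A group with a locally compact cone is virtually nilpotent, by work of Gromov and Hrushovski \cite{G1,Hr}. A group whose cones are all real trees is hyperbolic \cite{G2}, and for finitely presented groups one cone suffices, by the appendix of Kapovich and Kleiner to \cite{OOS}.

For mapping class groups, the closest known result is quasi-isometric rigidity, due to Behrstock, Kleiner, Minsky and Mosher \cite{BKMM} and to Hamenst\"adt \cite{Ha}. Further proofs are in \cite{Bo,BHS}. All of them start from a quasi-isometry, which makes the unknown group quasi-act on the mapping class group. An equivalence between cones provides nothing of the kind, because it need not come from maps between the groups. Indeed the conclusion of quasi-isometric rigidity is false for such equivalences. The cones of $\Mod(S)$ have cut-points, and the comparison theorems for tree-graded cones in \cite{Si1} (see also \cite{OS}) show that $\Mod(S)*\Z$ has the same cones as $\Mod(S)$.

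So the best one can hope for is that a group with these cones \emph{contains} the mapping class group. We prove that this is so. We also show that quasi-isometric rigidity itself can be tested at a single scale. The notions used below are recalled in Section 2.

\subsection{Main results}

Throughout, $S$ is a connected orientable surface of finite type whose pants decompositions have at least two curves, and $M$ is the automorphism group of its curve complex $\calC(S)$. We fix a finite presentation of $M$, with symmetric generating set. A \emph{virtual isomorphism} is a homomorphism with finite kernel and image of finite index.

By work of Ivanov, Korkmaz and Luo (see \cite{Lu}), the natural map $\Mod^\pm(S)\to M$ is a virtual isomorphism. It is an isomorphism unless $S$ is the twice-punctured torus or the closed surface of genus two. These two surfaces have the same curve complexes as the spheres with five and six punctures. We may therefore assume that $M=\Mod^\pm(S)$.

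We rely on two known theorems.
\begin{enumerate}
\item A homeomorphism between asymptotic cones of $M$ takes Dehn twist flats to Dehn twist flats \cite[Section 9]{BKMM}. (This is stated there for self-homeomorphisms. It is proved by characterizing these flats topologically, so it applies equally to two different cones.)
\item There are finite subcomplexes $\calX_1\subseteq\calX_2\subseteq\dots$ with union $\calC(S)$ such that every injective simplicial map $\calX_i\to\calC(S)$ is the restriction of a unique element of $M$ \cite{AL}.
\end{enumerate}

\begin{thm}\label{contains}
Let $G$ be a finitely generated group. Suppose that, for some $K$, every asymptotic cone of $G$ is $K$-bilipschitz equivalent to an asymptotic cone of $M$. Then there are a subgroup $H\leq G$ and a virtual isomorphism $H\to M$.
\end{thm}

\begin{proof}
Proposition \ref{biset} provides a non-empty set $F$ with commuting actions of $G$ on the left and $M$ on the right. The action of $G$ has finite stabilizers and finitely many orbits, and that of $M$ is free.

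Fix $f\in F$ and let $H$ be the stabilizer in $G$ of the orbit $fM$. The rule $gf=f\psi(g)$ defines a homomorphism $\psi:H\to M$. Its kernel is the stabilizer of $f$, so it is finite. If $gfu=fv$ with $g\in G$ and $u,v\in M$, then $g\in H$ and $\psi(g)u=v$. Hence the index of $\psi(H)$ is at most the number of $G$-orbits in $F$.
\end{proof}

In the next statement $B_G(t)$ is the ball of radius $t$ about the identity, for the word metric of the given presentation. Note that $\epsilon$ does not depend on $G$.

\begin{thm}\label{onescale}
For every $K\geq1$ there is $\epsilon>0$ with the following property. Let $t,r\geq1/\epsilon$, and let $G$ be given by a finite presentation with relators of length at most $t$. Suppose that $\phi:B_G(t/\epsilon)\to M$ satisfies $\phi(1)=1$ and
$$\frac1K\,\frac{d(x,y)}{t}-\epsilon\;\leq\;\frac{d(\phi x,\phi y)}{r}\;\leq\;K\,\frac{d(x,y)}{t}+\epsilon$$
for all $x,y$, and that every element of $B_M(r/(2K\epsilon))$ is within $\epsilon r$ of the image of $\phi$. Then there is a virtual isomorphism $G\to M$.
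\end{thm}

\begin{proof}
Otherwise there are counterexamples $(G_n,t_n,r_n,\phi_n)$ for a sequence $\epsilon_n\to0$. Extend each $\phi_n$ arbitrarily to $G_n$. The ultralimit of the $\phi_n$ is a $K$-bilipschitz homeomorphism from the ultralimit of the spaces $(G_n,d/t_n)$ onto $\Cone_\omega(M,r_n)$. By Proposition \ref{homs} it is also the ultralimit of homomorphisms $\psi_n:G_n\to M$. By Proposition \ref{virtual}, almost every $\psi_n$ is a virtual isomorphism, a contradiction.
\end{proof}

Following Cornulier \cite{Co}, call $\phi:G\to M$ a \emph{sublinear bilipschitz equivalence} if there are $K$ and a non-decreasing function $e(s)=o(s)$ such that
$$d(x,y)/K-e(|x|+|y|)\leq d(\phi x,\phi y)\leq Kd(x,y)+e(|x|+|y|)$$
and $d(u,\phi(G))\leq e(|u|)$ for all $x,y\in G$ and $u\in M$. Quasi-isometries are the case of bounded $e$. Rigidity of lattices under these maps was studied by Grayevsky \cite{Gra}.

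\begin{cor}\label{sbe}
A finitely generated group that is sublinearly bilipschitz equivalent to $M$ admits a virtual isomorphism to $M$.
\end{cor}

\begin{proof}
The equivalence $\phi:G\to M$ induces homeomorphisms between asymptotic cones. The cones of $M$ are simply connected, since its Dehn function is quadratic \cite{Mo,Pa}. So all cones of $G$ are simply connected, and $G$ is finitely presented \cite{G2,Dr}. After a translation we have $\phi(1)=1$, and Theorem \ref{onescale} applies with $t=r$ sufficiently large.
\end{proof}

The cones of $M$ are bilipschitz equivalent to $CAT(0)$ spaces \cite{Bo}. The next corollary says that no $CAT(0)$ group accounts for this.

\begin{cor}\label{cat}
If $S$ has genus at least $3$, then no $CAT(0)$ group satisfies the hypothesis of Theorem \ref{contains}.
\end{cor}

\begin{proof}
We combine the theorem with a standard obstruction (compare \cite{KL}). The group $M$ contains the fundamental group $U$ of the unit tangent bundle of a closed surface of genus two, as the disc-pushing subgroup of a subsurface \cite{FM}. Since the Euler class is non-zero, every homomorphism from a finite index subgroup of $U$ to $\Z$ kills the centre.

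Suppose that $G$ is a $CAT(0)$ group and $\psi:H\to M$ is as in Theorem \ref{contains}. Let $J=\psi^{-1}(U)$, and let $z\in J$ map to a non-trivial central element. The conjugates of $z$ in $J$ lie in the finite set $z\ker\psi$, so its centralizer in $J$ has finite index. By \cite[II.6.12]{BH}, a finite index subgroup of this centralizer has $\langle z\rangle$ as a direct factor. The projection to $\langle z\rangle$ kills finite subgroups. It therefore descends to a finite index subgroup of $U$, where it does not kill the centre. This is a contradiction.
\end{proof}

The idea behind Theorem \ref{contains} is that the cone contains a discrete object. A point of a cone of $M$ is represented by many sequences in $M$, and we call such a sequence a frame. By (1) and (2), the frames and the right action of $M$ on them can be read off from the metric. Being canonical, they can be approximated inside $G$. Being discrete, they turn the approximation into an exact action of $M$.

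Some ingredients have precedents. The passage from invariance to approximability is a version of Beth's definability theorem. Saturated models were applied to asymptotic cones in \cite{KSTT}, and finite rigid sets were used in \cite{DKN} to interpret the Cayley graph of $M$ in the curve graph. Following a flat from one scale to the next goes back to \cite{KlL} and is also used in \cite{BKMM}. The covering argument of Proposition \ref{virtual} is in the style of Macbeath \cite{Ma}. For graphs whose large balls are exactly isometric, results related to Theorem \ref{onescale} are in \cite{ST}.

Our proof of Theorem \ref{contains} uses all scales and a uniform constant $K$. We do not know whether, for finitely presented $G$, a single cone would suffice.

\section{Background}

We refer to \cite{Dr,DS} for asymptotic cones. Ultrafilters are non-principal and are defined on countable sets. Once an ultrafilter $\omega$ is fixed, assertions about the index $n$ are meant for $\omega$-almost every $n$.

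\begin{defn}
Let $G$ be a group with a word metric, and let $\olim t_n=\infty$. A sequence $(x_n)$ in $G$ is \emph{bounded} if $\olim|x_n|/t_n<\infty$. The \emph{asymptotic cone} $\Cone_\omega(G,t_n)$ is the metric space obtained from the bounded sequences and the pseudo-metric $\olim d(x_n,y_n)/t_n$. We write $[x_n]$ for its points and $o$ for the point $[1]$.

For subsets $A_n\subseteq G$, the set $\olim A_n$ consists of the points $[x_n]$ with $x_n\in A_n$. It is closed. A map $\Phi$ between cones is the \emph{ultralimit} of maps $\phi_n$ if, for every bounded $(x_n)$, the sequence $(\phi_nx_n)$ is bounded and $\Phi[x_n]=[\phi_nx_n]$.
\end{defn}

The same definitions apply when $G$ varies with $n$. Bounded sequences form a group, which acts transitively on the cone by isometries.

\begin{rem}\label{uniform}
Suppose that every bounded sequence has a given property for almost every $n$. Then, for each $N$ and almost every $n$, all elements of $B_G(Nt_n)$ have the property. Otherwise a choice of counterexamples would be a bounded sequence. The same holds for tuples.
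\end{rem}

\begin{rem}\label{iterate}
Given ultrafilters $\omega_j$ and $\eta$ on $\N$, declare a set $A\subseteq\N\times\N$ to be large if $\{n:(j,n)\in A\}$ is $\omega_j$-large for $\eta$-almost every $j$. This is an ultrafilter. An ultraproduct over it is the $\eta$-ultraproduct of the $\omega_j$-ultraproducts. Likewise, the cone of $G$ that it defines with scaling factors $t_{j,n}$ is the $\eta$-ultralimit of the cones $\Cone_{\omega_j}(G,t_{j,n})$; see \cite[Section 3]{DS}.
\end{rem}

Next we recall some facts on Dehn twists. For a pants decomposition $P$, let $A_P$ be the free abelian group generated by the twists $T_\beta$, $\beta\in P$. It is a normal subgroup of finite index in the stabilizer of $P$. There are finitely many $M$-orbits of pants decompositions. Every curve is the only common curve of some two pants decompositions, and there are two pants decompositions with no common curve.

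Fix a complete marking $\mu$. For a curve $\alpha$ and $x,y\in M$, let $d_\alpha(x,y)$ be the diameter of the projection of $x\mu\cup y\mu$ to the annular complex of $\alpha$. These functions satisfy the triangle inequality, and $d_{u\alpha}(ux,uy)=d_\alpha(x,y)$ for $u\in M$.

\begin{lemma}[see {\cite[Section 2]{MM}}]\label{annular}
There is $C$ such that $d_\alpha(x,y)\leq Cd(x,y)+C$ for all $\alpha,x,y$. Moreover, for each $P$ there is $C_P$ such that, for all $a=\prod T_\beta^{k_\beta}$ and $a'=\prod T_\beta^{k'_\beta}$ in $A_P$,
\begin{enumerate}[(i)]
\item $d_\alpha(a,a')$ differs from $|k_\alpha-k'_\alpha|$ by at most $C_P$ if $\alpha\in P$;
\item $d_\alpha(a,a')\leq C_P$ if $\alpha\notin P$.
\end{enumerate}
\end{lemma}

Part (ii) holds because $\alpha$ crosses some $\beta\in P$, and the projections of $a\mu$ and $a'\mu$ are both uniformly close to that of $\beta$.

Finally, we need a little model theory; see \cite{CK}. For $t>0$, let $G_t$ be the structure with underlying set $G$ and, for each positive rational $q$, the binary relation $d(x,y)\leq qt$. Left translations are automorphisms of $G_t$. The \emph{type} of a tuple is the set of first-order formulas that it satisfies. The types of tuples of a given length lie in a compact metrizable space. By \L o\'s's theorem, the type of a tuple in an ultraproduct is the ultralimit of the types of its coordinates.

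\begin{lemma}[{\cite[Sections 5.1 and 6.1]{CK}}]\label{keisler}
Assume the Continuum Hypothesis. If tuples in two ultraproducts $\prod_\omega G_{t_n}$ and $\prod_{\omega'}G_{t'_n}$ have the same type, then some isomorphism between the ultraproducts takes one tuple to the other.
\end{lemma}

Our theorems do not depend on the Continuum Hypothesis. It will be eliminated at the one place where this lemma is used.

\section{Description of the frames}

In this section $Z=\Cone_\omega(M,r_n)$, and $\rho$ is its metric.

\subsection{Flats and lines}

\begin{defn}
A \emph{frame} of $Z$ is a bounded sequence $m=(m_n)$ in $M$, considered up to equality for almost every $n$. Frames form a group $\Fr(Z)$. It contains $M$ as the constant sequences, so $M$ acts freely on it by right multiplication. The \emph{position} of $m$ is $p(m)=[m_n]$. For a pants decomposition $P$ and a curve $\alpha$, put
$$Q(m,P)=\olim m_nA_P,\qquad L(m,\alpha)=\olim m_n\langle T_\alpha\rangle.$$
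\end{defn}

Note that $p(mu)=p(m)$ for $u\in M$. An \emph{$\omega$-curve} is a sequence of curves, up to equality for almost every $n$. Thus $m\alpha$ is an $\omega$-curve and $mP$ is a finite set of $\omega$-curves. Let $\calC(Z)$ be the set of all $m\alpha$, and $\calP(Z)$ the set of all $mP$. By the facts on $A_P$ recalled above, $Q(m,P)$ depends only on $mP$, and the sets $Q(m,P)$ are exactly the Dehn twist flats of \cite{BKMM}.

Each $\omega$-curve $a=(\alpha_n)$ defines a pseudo-metric
$$d_a([x_n],[y_n])=\olim d_{\alpha_n}(x_n,y_n)/r_n$$
on $Z$, and $d_a\leq C\rho$. By Lemma \ref{annular}, the map
$$q:\R^P\to Q(m,P),\qquad q(k)=\Big[m_n\prod_{\beta\in P}T_\beta^{\lfloor k_\beta r_n\rfloor}\Big]$$
is a bilipschitz homeomorphism, and
\begin{equation}\label{coords}
d_{m\beta}(q(k),q(k'))=|k_\beta-k'_\beta|\ \text{ for }\beta\in P,\qquad d_a=0\ \text{ on }Q(m,P)\text{ for }a\notin mP.
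\end{equation}
For $\alpha\in P$, the line $L(m,\alpha)$ is the image of the $\alpha$-axis.

\begin{lemma}\label{flats}
\begin{enumerate}[(i)]
\item $Q(m,P)=Q(m',P')$ if and only if $mP=m'P'$.
\item Let $Q_i=Q(m^i,P_i)$ for $i=1,\dots,j$. The sets $m^iP_i$ have a common element if and only if, for some $R$, the intersection of the $R$-neighbourhoods of the $Q_i$ is unbounded.
\item $Q(m,P)\cap Q(m,P')$ equals $L(m,\alpha)$ if $P\cap P'=\{\alpha\}$, and equals $\{p(m)\}$ if $P\cap P'=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $a\in mP\setminus m'P'$, then $d_a$ vanishes on $Q(m',P')$ but not on $Q(m,P)$.

(ii) Suppose that $(\alpha_n)$ is a common element. For $k\in\R$, the sequence $(T_{\alpha_n}^{\lfloor kr_n\rfloor})$ is bounded, and so defines an isometry of $Z$. These isometries preserve every $Q_i$. The images of $p(m^1)$ under them form an unbounded set, at constant distance from each $Q_i$.

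Now suppose that there is no common element. Each $a\in m^1P_1$ is missing from some $m^iP_i$, so $d_a$ is at most $2CR$ on the $R$-neighbourhood of that $Q_i$. By \eqref{coords}, all coordinates are bounded on the set of points of $Q_1$ that are within $2R$ of every $Q_i$. So the intersection is bounded.

(iii) Both flats contain $p(m)=q(0)$. If $q(k)\in Q(m,P')$, then \eqref{coords} gives $k_\beta=0$ for all $\beta\in P\setminus P'$. The reverse inclusions are clear.
\end{proof}

\subsection{Codes}

Let $\calX$ be the vertex set of $\calX_1$, and let $I=\{0\}\sqcup\calX$. Only the identity of $M$ fixes $\calX$ pointwise. The distance between two tuples is the largest distance between corresponding entries.

\begin{defn}
A \emph{code} for a frame $m$ is a tuple $c\in Z^I$ with $c_0=p(m)$ and $c_\alpha\in L(m,\alpha)$ for all $\alpha\in\calX$. Its \emph{size} is $\min_\alpha\rho(c_0,c_\alpha)$.
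\end{defn}

Frames with the same position can be told apart by their codes, with a definite margin.

\begin{lemma}\label{separation}
There is $\lambda_0>0$, depending only on $M$ and its word metric, with the following property. If $c,c'$ are codes for $m,m'$ and $\rho(c,c')<\lambda_0\size(c)$, then $m=m'$.
\end{lemma}

\begin{proof}
Suppose that $m\neq m'$. Then $m\alpha\neq m'\alpha$ for some $\alpha\in\calX$. Choose $P,P'$ with $P\cap P'=\{\alpha\}$. The $\omega$-curve $m\alpha$ is missing from $m'P$ or from $m'P'$, and both corresponding flats contain $L(m',\alpha)$. So $d_{m\alpha}(c'_0,c'_\alpha)=0$, and hence
$$d_{m\alpha}(c_0,c_\alpha)\leq2C\rho(c,c').$$
On the other hand, \eqref{coords} gives $\rho(c_0,c_\alpha)\leq|T_\alpha|\,d_{m\alpha}(c_0,c_\alpha)$. We can take $\lambda_0=1/(2C\max_{\alpha\in\calX}|T_\alpha|)$.
\end{proof}

\begin{prop}\label{frames}
Let $h:Z\to Z'$ be a bilipschitz homeomorphism between asymptotic cones of $M$. There is a unique map $h_*:\Fr(Z)\to\Fr(Z')$ such that
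$$h(p(m))=p(h_*m)\quad\text{and}\quad h(L(m,\alpha))=L(h_*m,\alpha)$$
for all frames $m$ and curves $\alpha$. It is a bijection, and $h_*(mu)=(h_*m)u$ for all $u\in M$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{separation}. Once existence is known, uniqueness shows that $(h^{-1})_*$ is inverse to $h_*$. Write $Z'=\Cone_{\omega'}(M,r'_n)$.

By (1) and Lemma \ref{flats}(i), $h$ induces a bijection $\calP(Z)\to\calP(Z')$. Call a subfamily of $\calP(Z)$ \emph{centred} if any finitely many of its members have a common element. By Lemma \ref{flats}(ii), our bijection and its inverse preserve centred families.

The members of $\calP(Z)$ are finite sets, so all members of a centred family have a common element. For $a\in\calC(Z)$, the members of $\calP(Z)$ that contain $a$ have intersection exactly $\{a\}$. Thus the maximal centred families correspond bijectively to the elements of $\calC(Z)$. We obtain a bijection $h_\#:\calC(Z)\to\calC(Z')$ which takes $mP$ to the member of $\calP(Z')$ that defines the flat $h(Q(m,P))$.

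Fix a frame $m$. The map $\alpha\mapsto h_\#(m\alpha)$ is injective. It takes disjoint curves to almost everywhere disjoint $\omega'$-curves, because two disjoint curves lie in a common pants decomposition. So its restriction to $\calX_i$ is represented by a sequence of injective simplicial maps $\calX_i\to\calC(S)$. By (2), these are restrictions of elements $m'_n\in M$. Up to equality almost everywhere, the sequence $m'=(m'_n)$ is determined by its effect on $\calX_1$, and so does not depend on $i$. Therefore
\begin{equation}\label{sharp}
h_\#(m\alpha)=m'\alpha\quad\text{for every curve }\alpha.
\end{equation}

We check that $m'$ is bounded. Take $P,P'$ with no common curve. Since $m'P$ and $m'P'$ belong to $\calP(Z')$, there are $a_n\in A_P$ and $a'_n\in A_{P'}$ such that $(m'_na_n)$ and $(m'_na'_n)$ are bounded. Then $d(a_n,a'_n)=O(r'_n)$. For $\beta\in P$, Lemma \ref{annular} gives
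$$d_\beta(1,a_n)\leq d_\beta(1,a'_n)+d_\beta(a'_n,a_n)=O(r'_n).$$
So the exponents of $a_n$ are $O(r'_n)$. Hence $(a_n)$ is bounded, and so is $m'$.

Put $h_*m=m'$. By \eqref{sharp}, $h(Q(m,P))=Q(m',P)$ for every $P$. Lemma \ref{flats}(iii) now gives the two required equalities. Replacing $\alpha$ by $u\alpha$ in \eqref{sharp} gives $h_*(mu)=m'u$.
\end{proof}

\begin{conv}\label{intrinsic}
Let $X$ be a metric space with a bilipschitz homeomorphism to a cone of $M$. We use it to transport to $X$ the frames, with their positions, lines, codes and right $M$-action. By Proposition \ref{frames}, the result does not depend on the homeomorphism or on the cone. In particular it is preserved by isometries and by rescaling. If the homeomorphism is $K$-bilipschitz, then Lemma \ref{separation} holds in $X$ with the constant $\lambda=\lambda_0/K^2$.
\end{conv}

\section{From the cones to the group}

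\subsection{Approximate codes}

In this subsection $G$ and $K$ are as in Theorem \ref{contains}. The letter $t$ and all scaling factors for $G$ range over powers of $2$.

Let $X$ be a cone of $G$. For $c\in X^I$ and a frame $f$ of $X$, the distance from $c$ to the set of codes for $f$ is
$$\delta(c,f)=\max\Big\{d(c_0,p(f)),\ \max_{\alpha\in\calX}d(c_\alpha,L(f,\alpha))\Big\}.$$
For $u\in M$ and $c,c'\in X^I$, put
$$D^u(c,c')=\inf_f\,\max\{\delta(c,f),\delta(c',fu)\},\qquad D(c)=D^1(c,c).$$
Thus $D(c)$ is the distance from $c$ to the set of all codes. These functions were defined using a map that has no relation to the group $G$. We now show that they nevertheless come from $G$.

\begin{lemma}\label{transfer}
For each $u\in M$ there are functions $D^u_t:G^I\times G^I\to[0,\infty)$, invariant under the diagonal left action of $G$, such that in every cone $\Cone_\omega(G,t_n)$ we have
$$D^u([c^n],[c'^n])=\olim D^u_{t_n}(c^n,c'^n)$$
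for all bounded sequences of tuples $(c^n)$ and $(c'^n)$.
\end{lemma}

\begin{proof}
A pair of bounded sequences of tuples gives a tuple in the ultraproduct $\prod_\omega G_{t_n}$. Let $\calT$ be the set of all types that arise in this way, as $\omega$ and $(t_n)$ vary.

\emph{The value of $D^u$ depends only on the type.} Consider two such tuples with the same type, in two ultraproducts. Assume first the Continuum Hypothesis. Lemma \ref{keisler} gives an isomorphism that matches the tuples. It preserves all the relations $d(x,y)\leq qt$, and the bounded sequences are those at finite rescaled distance from the tuples. So it induces an isometry between the two cones that matches the tuples. By Convention \ref{intrinsic}, the two values of $D^u$ agree.

In general, force with the countable partial functions from the first uncountable ordinal to $\R$. This forcing is countably closed and makes the Continuum Hypothesis true \cite{Je}. It adds no countable sequences of elements of the ground model. So our ultrafilters remain ultrafilters. The ultraproducts, the cones, their chosen maps to cones of $M$, the frames and the two values of $D^u$ are all unchanged. Proposition \ref{frames} is a theorem of ZFC, so the previous paragraph applies in the extension and shows that the two real numbers are equal.

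\emph{The resulting function on $\calT$ is continuous.} Let $\tau_j\to\tau$ in $\calT$. Realize $\tau_j$ by tuples $(c^j,c'^j)$ with $c^j_0=1$, and let $X_j$ be the corresponding cone. The diameters of these tuples in $X_j$ are bounded for large $j$, because a bound is expressed by a formula in $\tau$. Fix any ultrafilter $\eta$ on $\N$. By Remark \ref{iterate}, the $\eta$-ultralimit $X$ of the $X_j$ is a cone of $G$, and the tuples combine to a tuple of type $\tau$.

Choose $K$-bilipschitz homeomorphisms $X_j\to Z_j$ to cones of $M$, preserving the base points. Since $K$ does not depend on $j$, their ultralimit is a $K$-bilipschitz homeomorphism from $X$ to the ultralimit $Z$ of the $Z_j$. Again by Remark \ref{iterate}, $Z$ is a cone of $M$. Its frames are the sequences of frames of the $Z_j$ with bounded positions, up to equality $\eta$-almost everywhere. The action of $M$ is coordinatewise, and positions and lines in $Z$ are ultralimits of positions and lines.

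It follows that $\delta$ commutes with the ultralimit. So does $D^u$, because frames that nearly realize the infimum have bounded positions. Thus $D^u(\tau)=\eta\text{-}\!\lim D^u(\tau_j)$. As $\eta$ is arbitrary, $D^u(\tau_j)\to D^u(\tau)$.

\emph{Definition of $D^u_t$.} Fix a metric on the space of types. For each $t$ and each type $\sigma$, choose $\pi_t(\sigma)\in\calT$ whose distance from $\sigma$ is less than $\operatorname{dist}(\sigma,\calT)+1/t$. Put $D^u_t(c,c')=D^u(\pi_t(\sigma))$, where $\sigma$ is the type of $(c,c')$ in $G_t$. This function is $G$-invariant. For bounded sequences, the types $\sigma_n$ converge along $\omega$ to the type $\tau\in\calT$ of the tuple in the ultraproduct. Then $\pi_{t_n}(\sigma_n)$ also converges to $\tau$, and continuity finishes the proof.
\end{proof}

Write $D_t(c)=D^1_t(c,c)$.

\begin{lemma}\label{approx}
There are $G$-invariant sets $E_t\subseteq G^I$, consisting of tuples with $t\leq d(c_0,c_\alpha)\leq3t$ for all $\alpha\in\calX$, such that the following hold in every cone $X=\Cone_\omega(G,t_n)$.
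\begin{enumerate}[(i)]
\item If $c^n\in E_{t_n}$ is bounded, then $[c^n]$ is a code for a unique frame of $X$.
\item Every frame of $X$ is obtained in this way.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\in G^I$ of diameter at most $6t$, let
$$e_t(c)=\inf_{c'\in G^I}\max\{D_t(c'),\ d(c,c')/t-D_t(c)\}.$$
There are finitely many $G$-orbits of such tuples, so $\theta_t=1/t+\max_ce_t(c)$ is finite.

We claim that $\theta_t\to0$. If not, there are $\theta>0$, $t_n\to\infty$ and tuples $c^n$ with $c^n_0=1$ and $e_{t_n}(c^n)\geq\theta$. In the corresponding cone there is a code $[c'^n]$ within $D([c^n])+\theta/2$ of $[c^n]$. Using $c'^n$ in the infimum, Lemma \ref{transfer} gives $\olim e_{t_n}(c^n)\leq\theta/2$, a contradiction.

Let $E_t$ consist of the tuples with $D_t(c)\leq\theta_t$ and $t\leq d(c_0,c_\alpha)\leq3t$ for all $\alpha$.

(i) The tuple $c=[c^n]$ has $D(c)=0$, so it is a limit of codes. Their sizes are eventually greater than $1/2$, so by Lemma \ref{separation} they are eventually codes for the same frame. Lines are closed, so $c$ is a code for this frame. The same lemma gives uniqueness.

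(ii) Lines are connected and unbounded, so every frame has a code $[c^n]$ with $d([c^n_0],[c^n_\alpha])=2$ for all $\alpha$. Then $\olim D_{t_n}(c^n)=0$. By the definition of $\theta_t$, there are tuples $c'^n$ with $D_{t_n}(c'^n)\leq\theta_{t_n}$ and $d(c^n,c'^n)/t_n\leq D_{t_n}(c^n)+\theta_{t_n}$. They belong to $E_{t_n}$ and define the same code.
\end{proof}

\begin{prop}\label{biset}
There is a non-empty set $F$ with commuting actions of $G$ on the left and $M$ on the right, such that $G$ has finite stabilizers and finitely many orbits, and $M$ acts freely.
\end{prop}

\begin{proof}
Let $\lambda$ be as in Convention \ref{intrinsic}. For $u\in M$, define a $G$-invariant relation on $G^I$ by
$$c\sim^u_tc'\iff d(c_0,c'_0)\leq t\ \text{ and }\ D^u_t(c,c')<\lambda/2.$$

Consider a cone $X=\Cone_\omega(G,t_n)$ and bounded sequences $c^n\in E_{t_n}$ and $c'^n\in E_{t_n}\cup E_{2t_n}$. Doubling the scaling factors only rescales $X$, and does not change its frames. So the limits $c,c'$ are codes of size at least $1$ for frames $f,f'$ of $X$. We claim that
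\begin{equation}\label{dictionary}
c^n\sim^u_{t_n}c'^n\ \text{ for almost every }n\iff f'=fu.
\end{equation}
If $f'=fu$, then $c_0=c'_0$ and $D^u(c,c')=0$, and Lemma \ref{transfer} gives the left-hand side. Conversely, the left-hand side gives $D^u(c,c')<\lambda$. So there is a frame $f''$ with $\delta(c,f'')<\lambda$ and $\delta(c',f''u)<\lambda$. By Lemma \ref{separation}, $f''=f$ and $f''u=f'$.

We deduce that there is $t_0$ such that the following hold for all $t\geq t_0$.
\begin{enumerate}[(a)]
\item $E_t$ is non-empty, and $\sim^1_t$ is an equivalence relation on it. Let $F_t$ be the quotient.
\item For each generator $s$ of $M$, the relation $\sim^s_t$ on $E_t$ is the preimage of the graph of a map $F_t\to F_t$.
\item These maps satisfy the defining relations of $M$, including $ss^{-1}=1$. So they define a right action of $M$.
\item The relation $\sim^1_t$ between $E_t$ and $E_{2t}$ is the preimage of the graph of a bijection $F_t\to F_{2t}$, which commutes with the generators of $M$.
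\end{enumerate}

Indeed, $E_t$ is non-empty for large $t$ by Lemma \ref{approx}(ii). Since $M$ is finitely presented, the rest amounts to finitely many assertions, of two kinds.

Those of the first kind say that certain relations among a fixed number of tuples imply another one. Transitivity and the relators are examples. Suppose that one of them fails for a sequence $t_n\to\infty$. The tuples involved are at mutual distance $O(t_n)$, so after a left translation they form bounded sequences. By \eqref{dictionary}, the corresponding implication then fails for frames of a cone. But for frames it is a formal consequence of the fact that $M$ acts.

Those of the second kind say that each tuple is related to some tuple, for instance that each $c\in E_t$ has some $c'\in E_t$ with $c\sim^s_tc'$. Suppose that this fails for tuples $c^n\in E_{t_n}$ with $t_n\to\infty$. We may take $c^n_0=1$. Let $f$ be the resulting frame. Lemma \ref{approx}(ii) gives tuples $c'^n\in E_{t_n}$ that define $fs$, and \eqref{dictionary} gives a contradiction. The two existence assertions in (d) follow in the same way, using the scaling factors $t_n$ and $2t_n$.

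All the relations are $G$-invariant. So $G$ acts on $F_t$, this action commutes with that of $M$, and the bijections in (d) respect both actions. Let $F=F_{t_0}$. The tuples in $E_{t_0}$ have bounded diameter, so there are finitely many $G$-orbits. Each equivalence class is finite and $G$ acts freely on tuples, so stabilizers are finite.

It remains to see that $M$ acts freely. Suppose that $u=s_1\cdots s_k$ fixes a point of $F$. By (d), it fixes a point of $F_t$ for every $t\geq t_0$. For each such $t$ we get a closed chain of tuples in $E_t$, related in turn by $\sim^{s_1}_t,\dots,\sim^{s_k}_t$, and we may translate it to start at a tuple with $c_0=1$. By \eqref{dictionary}, a cone of $G$ has a frame $f$ with $fu=f$. The action on frames is free, so $u=1$.
\end{proof}

\subsection{Maps at a single scale}

We turn to Theorem \ref{onescale}. Again let $Z=\Cone_\omega(M,r_n)$. The group $\Fr(Z)$ acts on $Z$ by left multiplication. The map on frames induced by left multiplication by $v$ is $m\mapsto vm$, so this action is faithful.

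Given a map $h:M\to M$ and $x\in M$, choose $\kappa_n(h,x)\in M$ to be an element $y$ that minimizes
$$\max\Big\{d(h(x),y),\ \max_{\alpha\in\calX}d\big(h(xT_\alpha^{\lfloor r_n\rfloor}),\,y\langle T_\alpha\rangle\big)\Big\}.$$

\begin{lemma}\label{translation}
Suppose that a bilipschitz homeomorphism $h:Z\to Z$ is the ultralimit of maps $h_n:M\to M$. Then the sequence $(\kappa_n(h_n,1))$ is bounded, and $h$ is left multiplication by it.
\end{lemma}

\begin{proof}
Let $m$ be a frame. The points $p(m)$ and $[m_nT_\alpha^{\lfloor r_n\rfloor}]$, $\alpha\in\calX$, form a code $c$ for $m$ of positive size. So $h(c)$ is a code for $h_*m$ of positive size. Hence the minimum that defines $\kappa_n(h_n,m_n)$ is $o(r_n)$. It follows that $(\kappa_n(h_n,m_n))$ is a frame and that $h(c)$ is a code for it. By Lemma \ref{separation},
$$h_*m=(\kappa_n(h_n,m_n)).$$

We know that $h_*(ms)=(h_*m)s$ for every frame $m$ and generator $s$. Fix $N$. By Remark \ref{uniform}, for almost every $n$ we have
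$$\kappa_n(h_n,xs)=\kappa_n(h_n,x)s$$
for all $x\in B_M(Nr_n)$ and all generators $s$. Induction on $|x|$ gives $\kappa_n(h_n,x)=\kappa_n(h_n,1)x$ on this ball. As $N$ is arbitrary, $h_*m=(h_*1)m$ for every frame $m$. Taking positions proves the lemma.
\end{proof}

For the rest of the paper, $G_n$ is a finitely presented group with relators of length at most $t_n$, where $\olim t_n=\infty$. We let $X$ be the ultralimit of the spaces $(G_n,d/t_n)$, based at the identity. We assume that $\Phi:X\to Z$ is a $K$-bilipschitz homeomorphism with $\Phi(o)=o$.

\begin{prop}\label{homs}
If $\Phi$ is the ultralimit of maps $\phi_n:G_n\to M$, then it is the ultralimit of homomorphisms $\psi_n:G_n\to M$.
\end{prop}

\begin{proof}
For $y\in M$, let $\phi'_n(y)$ minimize $d(\phi_n(x),y)$ among the $x\in G_n$ with $|x|/t_n\leq K|y|/r_n+1$. If $(y_n)$ is bounded, then $\Phi^{-1}[y_n]$ has a representative in these balls, so the minimum is $o(r_n)$. Thus $\Phi^{-1}$ is the ultralimit of the $\phi'_n$.

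For $g\in G_n$, let $h_{n,g}:M\to M$ be the map $y\mapsto\phi_n(g\phi'_n(y))$, and put $\chi_n(g)=\kappa_n(h_{n,g},1)$. Let $\calG$ be the group of bounded sequences $g=(g_n)$ with $g_n\in G_n$. For $g\in\calG$, the bilipschitz homeomorphism $\Phi g\Phi^{-1}$ of $Z$ is the ultralimit of the maps $h_{n,g_n}$. By Lemma \ref{translation}, it is left multiplication by the frame $(\chi_n(g_n))$.

Since $\Fr(Z)$ acts faithfully, the map $g\mapsto(\chi_n(g_n))$ is a homomorphism $\calG\to\Fr(Z)$. By Remark \ref{uniform}, for each $N$ and almost every $n$,
$$\chi_n(gg')=\chi_n(g)\chi_n(g')\quad\text{for all }g,g'\in B_{G_n}(Nt_n).$$
In particular, the images of the generators satisfy the relators of $G_n$. They therefore define a homomorphism $\psi_n$. For each $N$ and almost every $n$, it agrees with $\chi_n$ on $B_{G_n}(Nt_n)$. Finally, for $g\in\calG$,
$$[\psi_n(g_n)]=\Phi g\Phi^{-1}(o)=\Phi[g_n].\qedhere$$
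\end{proof}

\begin{prop}\label{virtual}
If $\Phi$ is the ultralimit of homomorphisms $\psi_n:G_n\to M$, then almost every $\psi_n$ is a virtual isomorphism.
\end{prop}

\begin{proof}
We drop the index $n$, and put $U=B_M(2r)$ and $\Sigma=B_G(5Kt)$. Since $\Phi$ is a $K$-bilipschitz homeomorphism, Remark \ref{uniform} shows that the following hold for almost every $n$.
\begin{enumerate}[(a)]
\item Every $u\in U$ can be written as $\psi(\sigma)u'$ with $\sigma\in\Sigma$ and $|u'|\leq r/2$.
\item If $|g|\leq10Kt$ and $|\psi(g)|\leq4r$, then $g\in\Sigma$.
\item The generators of $G$ lie in $\Sigma$ and are mapped into $U$. The relators of $M$, including the words $ss^{-1}$, have length at most $r$.
\end{enumerate}

On $G\times U$, write $(g,u)\approx(g',u')$ if $g^{-1}g'\in\Sigma$ and $\psi(g)u=\psi(g')u'$. This relation is reflexive and symmetric, and it is transitive by (b). Let $Y$ be the quotient, and denote classes by $\langle g,u\rangle$. The group $G$ acts on $Y$ on the left. By (a), every class has a representative with $|u|\leq r/2$.

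For a generator $s$ of $M$, put $\langle g,u\rangle s=\langle g,us\rangle$, using any representative with $us\in U$. This is well defined. Starting from a representative with $|u|\leq r/2$, we can read a whole relator of $M$ without leaving $U$. So we have defined a right action of $M$, which commutes with the action of $G$. The map $\pi:Y\to M$ given by $\pi\langle g,u\rangle=\psi(g)u$ is $M$-equivariant.

Let $y=\langle1,1\rangle$. For $u\in U$ we have $yu=\langle1,u\rangle$, as we see by reading a geodesic word for $u$. If $x$ is a generator of $G$, then (c) gives
$$xy=\langle x,1\rangle=\langle1,\psi(x)\rangle=y\psi(x).$$
Hence $gy=y\psi(g)$ for all $g\in G$.

If $\psi(g)=1$, then $(g,1)\approx(1,1)$, so $g\in\Sigma$. Thus $\psi$ has finite kernel. For any $v\in M$, write $yv=\langle g,u\rangle$ and apply $\pi$ to obtain $v=\psi(g)u$. Thus $M=\psi(G)U$, and the image of $\psi$ has finite index.
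\end{proof}

\end{document}
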